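# The nuclear dimension of graph algebras and higher-rank graph algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Toeplitz algebra and the Cuntz–Krieger algebra of every finitely aligned $k$-graph have nuclear dimension at most $k^2+3k+1$. Hence every simple non-elementary $k$-graph algebra is $\mathcal Z$-stable and classifiable. We also prove the conjecture that every graph $C^*$-algebra has nuclear dimension at most one. Both results rest on a construction showing that amenable ample groupoids with isotropy of bounded order have $C^*$-algebras of nuclear dimension at most one.

## 1. Introduction

An Huef, Kang and Raeburn [1] study equilibrium states on the Toeplitz algebra $\mathcal TC^*(\Lambda)$ of a $k$-graph. They use its quotients on spaces of semi-infinite paths, and they give a groupoid model for it. For finite graphs, Christensen has since found all these states [2]. We take up the main structural question about the same algebras: do they have finite nuclear dimension? For simple algebras, this is the hypothesis under which $K$-theory and traces form a complete invariant.

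### Previous results

- **Rank one.** Evington, Faurot and Schafhauser [3] proved $\dim_{\rm nuc}C^*(E)\le2$ for every directed graph, and $\le 1$ when no path leads from an isolated cycle to another cycle. They report a slightly weaker independent bound of J. Wu and V. Wu. The bound $1$ is conjectured for all graphs [4, Problem LXXXIII]. In [3] it is left open even for two loops joined by an edge.
- **Higher rank.** The value one is known for classes of purely infinite $k$-graph algebras [5, 6, 7]. The dichotomy between stable finiteness and pure infiniteness was studied in [8].
- **Groupoids.** Finiteness is known for principal groupoids of finite dynamic asymptotic dimension [9], and for certain extensions with continuously varying isotropy [10]. It is also known for actions of finitely generated virtually nilpotent groups on finite-dimensional spaces [11], and for one-sided subshifts [12].
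- **Recent advances.** Following Glasner and Liu [13], Elek and Timár [14] proved classifiability for minimal principal amenable Cantor groupoids. Liu, Ma and Wu [15] proved almost unperforation of the type semigroup of minimal amenable ample groupoids. Guo, Li, Zhang and Zhu [16] proved that nuclear uniform Roe algebras have nuclear dimension at most one.

The groupoid of a $k$-graph is in general neither minimal nor principal, and its isotropy varies discontinuously.

### New results

**Theorem A.** *Let $G$ be a second countable amenable Hausdorff ample groupoid. Suppose there is a continuous cocycle $c:G\to\mathbb Z^k$ that is injective on each isotropy group. Then $\dim_{\rm nuc}C^*(G)\le k^2+3k+1$.*

This covers all Deaconu–Renault groupoids of $k$ commuting local homeomorphisms of a second countable, locally compact, zero-dimensional space.

**Corollary.** *Let $\Lambda$ be a countable finitely aligned $k$-graph.*

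1. *$\mathcal TC^*(\Lambda)$ and all its quotients, including $C^*(\Lambda)$ and the relative algebras of [1], have nuclear dimension at most $k^2+3k+1$.*
2. *If $C^*(\Lambda)$ is simple and non-elementary, then it is $\mathcal Z$-stable, has nuclear dimension at most one, and is classifiable. In particular it is stably finite or purely infinite.*

*Proof.* The path and boundary-path groupoids of $\Lambda$ are ample, Hausdorff and amenable, with $C^*$-algebras $\mathcal TC^*(\Lambda)$ and $C^*(\Lambda)$ [17, 18]; see also [1, Appendix B]. Theorem A with $c(x,n,y)=n$ gives (1). A simple separable non-elementary algebra of finite nuclear dimension is $\mathcal Z$-stable [19], and then has nuclear dimension at most one [20]. The UCT holds by [21], so the classification theorem applies (see [22]). The dichotomy follows from [23]. ∎

**Theorem B.** *For every directed graph $E$, $\dim_{\rm nuc}C^*(E)\le1$.*

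**Theorem C.** *Let $G$ be an amenable Hausdorff ample groupoid whose isotropy groups have uniformly bounded finite order. Then $\dim_{\rm nuc}C^*(G)\le1$.*

Theorem B settles the conjecture above. Theorem C assumes neither minimality nor second countability. Applied to coarse groupoids, it recovers the bound of [16]. Together with the preprint [24], which we do not otherwise use, the Corollary shows that $C^*(\Lambda)$ is $\mathcal Z$-stable exactly when it has no nonzero elementary ideal subquotient.

We do not determine the best constant for $k\ge2$. It is at least $k$, since $C(\mathbb T^k)$ is a $k$-graph algebra.

### Method

We cut the groupoid into compact pieces along *walls*. We arrange that the walls can be copied into *reservoirs* lying deep inside the pieces. An approximately central unitary then absorbs the walls, so they need no colour of their own.

Several ideas have precedents. Random tilings of amenable groupoids appear in [14], and we remove the randomness by the method of conditional expectations. Lemma 3.4 is inspired by the three-to-two comparison argument of [13]. The averaging in Section 4 goes back to Kishimoto [25], and the reuse of colours to Brake and Winter [26]. Separating short periods from long ones follows Hirshberg and Wu [11].

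## 2. Conventions

We have $\dim_{\rm nuc}B\le n-1$ if $\mathrm{id}_B$ is a point-norm limit of sums $\sum_{l=1}^n\varphi_l\psi_l$. Here $\psi_l:B\to F_l$ is completely positive and contractive (cpc), $F_l$ is finite-dimensional, and $\varphi_l:F_l\to B$ is cpc of order zero. We use these standard facts [27, 28].

- Bounds on nuclear dimension pass to quotients and to closures of directed unions.
- Cpc maps into finite-dimensional algebras extend from subalgebras.
- Cpc order zero maps on a finite-dimensional $F$ lift along quotient maps. Approximately order zero cpc maps on a fixed $F$ are close to exact ones, uniformly in the target.
- The convex hull of an approximate unit of an ideal contains a quasicentral approximate unit.

All groupoids are Hausdorff and ample. The corners over compact open sets of units have dense directed union in $C^*(G)$. **We therefore assume that $X=G^{(0)}$ is compact.**

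A *bisection* is always compact open, and is identified with its indicator function. For $L\subset G$ and $A\subset X$, put
$$L\cdot A=r(L\cap s^{-1}A),\qquad L|_A=L\cap s^{-1}A\cap r^{-1}A .$$
A *window* is a compact open symmetric set containing $X$. A clopen set $A$ is *$L$-small* if the subgroupoid $\langle L|_A\rangle$ generated by $L|_A$ is compact.

Amenability means the following. For every window $L$ and $\delta>0$ there is a locally constant, compactly supported $\xi:G\to\mathbb Q_{\ge0}$ with
$$\sum_{s(h)=x}\xi(h)=1\quad(x\in X),\qquad \sum_{s(h)=r(g)}|\xi(hg)-\xi(h)|<\delta\quad(g\in L).$$
It passes to open and closed subgroupoids and to action groupoids, and it makes the full and reduced algebras agree [29].

Given a window $K$ and an integer $\rho\geq1$, the *ramp* of a clopen set $A$ is
$$\tau_A(x)=\max\{0,\,1-\operatorname{dist}(x,A)/\rho\},$$
where distance counts $K$-steps. It is locally constant, equals $1$ on $A$, and is supported in $K^{\rho-1}\cdot A$. It changes by at most $1/\rho$ along arrows of $K$.

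A *frame* is a finite family $\mathcal T$ of disjoint nonempty bisections, closed under inverses and nonempty products, whose sources are pairwise equal or disjoint. These sources are its *cells*. The union $T$ of a frame is a compact open subgroupoid, and its span is a finite-dimensional $C^*$-algebra.

**Lemma 2.1.** *Given a compact open subgroupoid $T$ and finitely many locally constant functions on $T$, there is a frame with union $T$ on whose members these functions are constant.*

*Proof.* Partition $T$ into bisections on which the functions are constant. Make each finite fibre $T_x=T\cap s^{-1}(x)$ a labelled graph, labelling the edge $g\to hg$ by the piece containing $h$. Group the arrows $g$ by the isomorphism type of the doubly rooted graph $(T_{s(g)},s(g),g)$.

There are finitely many types, and the type is locally constant. The type of $g$ determines that of $g^{-1}$, and the types of two composable arrows determine that of their product. So the classes form a frame. ∎

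A bisection $\theta\subset G|_{T^{(0)}}$ *commutes with* $\mathcal T$ if $\theta S=S\theta$ for all $S\in\mathcal T$. It then preserves cells and has $T$-invariant source and range. Such bisections are closed under products, inverses, and restriction to $T$-invariant clopen sets. They are also closed under unions with disjoint sources and disjoint ranges.

## 3. Walls and reservoirs

In this section $G$ is amenable and its isotropy groups have order at most $\kappa$.

A clopen set $A$ is then $L$-small exactly when its components, under $L$-steps inside $A$, have bounded size. Indeed, if they have at most $D$ points, the fibres of $\langle L|_A\rangle$ have at most $\kappa D$ elements, so $\langle L|_A\rangle=(L|_A)^{\kappa D}$. Moving each vertex of a path to a nearby point of $A$ shows:
$$A\text{ is }L^{2i+j}\text{-small}\ \Longrightarrow\ L^i\cdot A\text{ is }L^j\text{-small}.\tag{3.1}$$

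**Lemma 3.1.** *Let $A$ be $L$-small and $C\in\mathbb N$. There is a window $L'$ such that $A\cup Z$ is $L$-small whenever $Z$ is clopen and $|Z\cap L'\cdot x|\le C$ for all $x$.*

*Proof.* Let $D$ bound the sizes of the components of $A$, and put $n=(C+1)(D+1)$. A simple $L$-path with $n$ vertices in $A\cup Z$ contains $C+1$ points of $Z$. For $L'=L^n$ there is no such path. ∎

A set *cuts* another if it meets it without containing it.

**Lemma 3.2.** *For every window $L$ and $\delta>0$ there are $L$-small sets $U_1,\dots,U_n$ and $M\ge1$ such that each $x$ lies in exactly $M$ of them, and at most $\delta M$ of them cut $L\cdot x$.*

*Proof.* First, for any window $L''$, each $x$ has an $L''$-small neighbourhood. Choose bisections $S_\gamma\ni\gamma$ for $\gamma\in G_x^x$. On a sufficiently small clopen neighbourhood $P$ of $x$ we have $S_\gamma S_{\gamma'}=S_{\gamma\gamma'}$ and $L''|_P\subset\bigcup_\gamma S_\gamma$. So the components of $P$ have at most $\kappa$ points.

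Take $\xi$ for $(L,\delta')$, supported in a window $L'\supset L$. Partition $X$ into finitely many $L'^3$-small sets $P_i$, and put
$$p_i(x)=\sum\{\xi(h):s(h)=x,\ r(h)\in P_i\}.$$
The support of $p_i$ lies in $L'\cdot P_i$, so it is $L$-small. Also $\sum_ip_i=1$, and $\sum_i|p_i(r(g))-p_i(s(g))|<\delta'$ for $g\in L$.

Let $M$ be a common denominator of all the values. List the sets $\{Mp_i\ge j\}$ for all $i$ and $1\le j\le M$. Fewer than $\delta'M$ of them separate the ends of a given $g\in L$. Take $\delta'=\delta/\max_x|L\cap s^{-1}(x)|$. ∎

**Lemma 3.3 (division).** *For every frame $\mathcal T$ and $q\geq1$ there is a constant $C$ with the following property. For every window $L$ there is a partition*
$$T^{(0)}=Y_1\sqcup\dots\sqcup Y_q\sqcup Z$$
*into $T$-invariant clopen sets such that any two $Y_i$ are the source and range of a bisection commuting with $\mathcal T$, and $|Z\cap L\cdot x|\le C$ for all $x$.*

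*Proof.* A *configuration* is a tuple of $C+1$ distinct arrows of $L$ with a common source $x$ and with ranges in $T^{(0)}$. The configurations form a compact space.

For an arrow $h$ in a configuration, record the cell of $r(h)$. Record also the partial map $S\mapsto h^{-1}Sh\in G_x^x$, defined on those $S\in\mathcal T$ that fix $r(h)$. There are at most $|\mathcal T|(\kappa+1)^{|\mathcal T|}$ records, and at most $\kappa|\mathcal T|$ of the arrows end in any one $T$-class. So for a suitable $C$ independent of $L$, each configuration contains $h_1,\dots,h_q$ with equal records and with ranges $y_i$ in distinct $T$-classes.

Let $\Delta\subset\mathcal T$ be the common stabiliser of the $y_i$. Conjugation by $\Delta$ fixes $g_i=h_ih_1^{-1}$. Choose a bisection $O_i\ni g_i$ invariant under this conjugation, with source and range in the cell of $y_1$. Take it so small that each $S\notin\Delta$ moves its source off itself and its range off itself. Then $\theta_i=\bigcup_{S\in\mathcal T}SO_iS^{-1}$ is a bisection commuting with $\mathcal T$.

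After restriction, the $\theta_i$ have a common source containing $y_1$ and disjoint ranges, and $\theta_1$ consists of units. Every nearby configuration has a tuple $(\theta_1y,\dots,\theta_qy)$ among its endpoints.

By compactness, finitely many such systems $(\theta_i)_i$ serve all configurations. Treat them in turn. Restrict each to the invariant clopen set of those $y$ whose tuple avoids all points already used. Let $Y_i$ be the union of the resulting $i$-th ranges. The remainder $Z$ contains no complete tuple of any of the original systems. So it does not contain all the endpoints of any configuration. ∎

Now let $\mathcal T$ have unit space $X$. For $T$-invariant locally constant $f,f'\ge0$, write $f\precsim f'$ if
$$f=\sum_iw_i1_{s(\theta_i)},\qquad\sum_iw_i1_{r(\theta_i)}\le f'$$
for finitely many bisections $\theta_i$ commuting with $\mathcal T$ and weights $w_i\ge0$. We call such data a *transport*.

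By splitting bisections, we may allow invariant locally constant weights. The relation is additive and is implied by $f\le f'$. It is also transitive: compose two transports, dividing the product of the weights by the middle function.

**Lemma 3.4 (rounding).** *If $3\cdot1_A\precsim1_{A'}$, then some bisection commuting with $\mathcal T$ has source $A$ and range inside $A'$.*

*Proof.* View $\bigsqcup_i\theta_i$ as the edge set of a weighted bipartite multigraph on disjoint copies of $A$ and $A'$. The total weight is $3$ at each point of $A$, and at most $1$ at each point of $A'$.

Apply Lemma 3.2 with $\delta=1/10$ and a window $L$ containing $T$ and every $T\theta_i$. Put $U_t'=\{x:T\cdot x\subset U_t\}$. Each vertex lies in at most $M$ of these sets. Each edge has both ends in at least $9M/10$ of them.

Treat $t=1,\dots,n$ in turn. By Lemma 2.1, $\langle L|_{U_t'}\rangle$ has a frame refining the restrictions of $\mathcal T$, $A$, $A'$, the $\theta_i$ and the current weights. Call the $T$-saturations of its cells *blocks*. Each $\theta_i|_{U_t'}$ maps blocks onto blocks, with constant weight on each. So the graph induced on $U_t'$ is a covering of a finite weighted bipartite multigraph whose vertices are blocks.

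If this finite graph has a cycle of positive edges, alternately raise and lower its weights until one vanishes. This preserves all vertex totals. Repeat until the positive edges form a forest. Root each tree and orient its edges towards the root. Pull the new weights and the orientation back to $U'_t$. Later steps can only remove positive edges.

For an edge $e$ that is still positive at the end, let $p(e)$ count the $t$ for which it points from $A$ to $A'$. Let $p'(e)$ count those for which it points the other way. Then $p(e)+p'(e)\ge9M/10$. Each orientation has out-degree at most one, so
$$\sum_{e\text{ at }x}p(e)\le M\quad(x\in A),\qquad\sum_{e\text{ at }y}p'(e)\le M\quad(y\in A').$$

Edge weights are at most $1$, so each $x\in A$ has at least three positive edges. One of them has $p(e)\le M/3$, and hence $p'(e)>M/2$. At each $x$, choose the positive edge with $p'(e)>M/2$ that has the least index $i$. No point of $A'$ is reached twice. The choices are locally constant and $T$-invariant, so they define the required bisection. ∎

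**Proposition 3.5.** *Let $L$ be a window, and let $\mathcal T_1,\dots,\mathcal T_p$ be frames with unit space $X$, with repetitions allowed. There are an $L$-small set $N$ and bisections $\theta_\lambda$ commuting with $\mathcal T_\lambda$ such that:*

- *$s(\theta_\lambda)\supset X\setminus N$ for every $\lambda$;*
- *the sets $L\cdot r(\theta_\lambda)$ are pairwise disjoint subsets of $N$.*

The wall is $X\setminus N$, and the reservoirs are the sets $r(\theta_\lambda)$.

*Proof.* We may assume $L\supset T_\lambda$ for all $\lambda$. It suffices to obtain $r(\theta_\lambda)\subset N$ in place of $L\cdot r(\theta_\lambda)\subset N$. Indeed, we can apply that version to $L^3$ and replace $N$ by $L\cdot N$.

**Step 1: a random model.** Choose $\delta>0$ with $6\delta\le(1-2\delta)/p$. Take $U_1,\dots,U_n$ from Lemma 3.2 for $(L^5,\delta)$. Let $\Omega=\{1,\dots,Q\}\times\{1,\dots,p\}$, and read its elements as pairs (priority, label). Choose $Q$ so large that $n$ independent uniform priorities are distinct with probability at least $1-\delta$.

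An element $\omega\in\Omega^n$ gives each $U_t$ a priority and a label. Let $I_\lambda(\omega)$ be the set of $x$ with the following property: among the $U_t$ meeting $L\cdot x$, a unique one has least priority, and it contains $L\cdot x$ and has label $\lambda$. Put $I(\omega)=\bigcup_\lambda I_\lambda(\omega)$ and
$$f_\lambda(x,\omega)=1[T_\lambda\cdot x\not\subset I(\omega)],\qquad h_\lambda(x,\omega)=1[T_\lambda\cdot x\subset I_\lambda(\omega)].$$

With probability at least $1-2\delta$, the set of least priority meeting $L^2\cdot x$ is unique and contains $L^2\cdot x$. Its label is uniform. Hence
$$3\,\mathbb Ef_\lambda(x,\cdot)\le6\delta\le(1-2\delta)/p\le\mathbb Eh_\lambda(x,\cdot).\tag{3.2}$$
These functions depend on $\omega_t$ only when $x\in V_{t,\lambda}:=T_\lambda L\cdot U_t$. This set lies in $V_t:=L^2\cdot U_t$, which is $L$-small by (3.1).

**Step 2: removing the randomness.** We choose, successively, locally constant functions $\omega_t:X\to\Omega$ that are constant on the $L$-components of $V_t$. Define $f_\lambda^t(x)$ and $h_\lambda^t(x)$ by substituting $\omega_1(x),\dots,\omega_t(x)$ and averaging over the remaining coordinates. They are locally constant and $T_\lambda$-invariant.

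Let $D$ bound the sizes of the $L$-components of all the $U_t$, and put $L_*=L^{D+1}$. We maintain $T_\lambda$-invariant clopen sets $Z_\lambda^t$, whose union $Z^t$ is $L_*$-small, such that
$$3f_\lambda^t\,1_{X\setminus Z_\lambda^t}\precsim h_\lambda^t\quad\text{relative to }\mathcal T_\lambda.\tag{3.3}$$
For $t=0$ this is (3.2), with $Z^0=\emptyset$.

Suppose stage $t-1$ is complete. For $i\in\Omega$, let $f_{\lambda,i}$ and $h_{\lambda,i}$ be the functions $f^t_\lambda$ and $h^t_\lambda$ that would result from the constant choice $\omega_t=i$. Their averages over $i$ are $f_\lambda^{t-1}$ and $h_\lambda^{t-1}$.

Choose a frame $\mathcal S$ for $\langle L|_{V_t}\rangle$ on whose cells all these functions, and the indicators of $V_{t,\lambda}$ and $Z_\lambda^{t-1}$, are constant. Require also that $\mathcal S$ refines each $\mathcal T_\lambda$ over $V_{t,\lambda}$. A bisection commuting with $\mathcal S$ then restricts on $V_{t,\lambda}$ to one commuting with $\mathcal T_\lambda$.

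We divide twice. Lemmas 3.3 and 3.1 give a division $V_t=\bigsqcup_{i\in\Omega}Y_i\sqcup Z'$ such that $Z^{t-1}\cup Z'$ is $L_*$-small. Set $\omega_t=i$ on $Y_i$. Over $V_{t,\lambda}$, transport the weight $f_{\lambda,i}/|\Omega|$ from $Y_i$ to each $Y_{i'}$. Outside $V_{t,\lambda}$ use the identity. With $Z'_\lambda=Z'\cap V_{t,\lambda}$, this gives
$$3f_\lambda^t\,1_{X\setminus(Z_\lambda^{t-1}\cup Z'_\lambda)}\precsim3f_\lambda^{t-1}\,1_{X\setminus Z_\lambda^{t-1}}\precsim h_\lambda^{t-1}.\tag{3.4}$$
The composite transports do not depend on how $\omega_t$ will be defined on $Z'$. Fix a window $L_0$ containing their bisections.

Next apply Lemma 3.3 to the restriction of $\mathcal S$ to $Z'$, obtaining $Z'=\bigsqcup_iY_i'\sqcup Z''$. For any window $L'$,
$$|L_0\cdot Z''\cap L'\cdot x|\le\big(\max_y|L_0\cdot y|\big)\,|Z''\cap L_0L'\cdot x|.$$
So by Lemma 3.1 we can arrange that $Z^{t-1}\cup Z'\cup L_0\cdot Z''$ is $L_*$-small.

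Set $\omega_t=i$ on $Y_i'$, and give it a fixed value on $Z''$ and outside $V_t$. Transport the weight $h_{\lambda,i}/|\Omega|$ from each $Y_{i'}\cup Y'_{i'}$ to $Y_i\cup Y'_i$. This gives
$$h_\lambda^{t-1}\,1_{X\setminus(Z''\cap V_{t,\lambda})}\precsim h_\lambda^t.\tag{3.5}$$

Let $Z_\lambda^t$ consist of $Z_\lambda^{t-1}\cup Z'_\lambda$ together with all points sent into $Z''\cap V_{t,\lambda}$ by a bisection of the composite transport (3.4). The added points form a $T_\lambda$-invariant clopen subset of $L_0\cdot Z''$. Now (3.4) and (3.5) give (3.3).

**Step 3: conclusion.** Put $I_\lambda=\{x:x\in I_\lambda(\omega(x))\}$ and $I=\bigcup_\lambda I_\lambda$. Since $\omega_t$ is constant on the components of $V_t$,
$$f_\lambda^n(x)=1[T_\lambda\cdot x\not\subset I],\qquad h_\lambda^n(x)=1[T_\lambda\cdot x\subset I_\lambda].$$

For the same reason, if $x\in I_\lambda$, then at every $y\in L\cdot x$ the set of least priority containing $y$ is the same $U_t$, with label $\lambda$. So the sets $L\cdot I_\lambda$ are disjoint. Also each $L$-component of $I$ lies in one $U_t$, and so has at most $D$ points. As $Z^n$ is $L^{D+1}$-small, $N=I\cup Z^n$ is $L$-small.

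Finally, apply Lemma 3.4 to (3.3) with $t=n$. It gives $\theta_\lambda$ with source containing $X\setminus N$ and range inside $I_\lambda$. ∎

## 4. Absorbing the walls

**Lemma 4.1.** *Let $b,b'$ be commuting positive contractions in a unital $C^*$-algebra $\mathcal C$. Suppose $W_1,\dots,W_m\in\mathcal C$ satisfy*
$$bW_j=b'W_j=\tfrac jmW_j,\qquad W_j^*W_j(b-b')=b-b'.$$
*Then there is a unitary $U\in\mathcal C$ with $\|b-U^*b'U\|\le2/m$.*

*Proof.* Put $D(t)=\operatorname{diag}(t,\frac1m,\frac2m,\dots,1)$, with coordinates $0,\dots,m$. There is a continuous path of unitaries $v(t)$, $0\le t\le1$, with
$$\|v(t)D(t)v(t)^*-D(0)\|\le1/m.$$
To get it, start at the identity. As $t$ runs through $[\frac{j-1}m,\frac jm]$, perform a further quarter rotation in coordinates $j-1$ and $j$.

Let $J$ be the ideal of $C^*(1,b,b')$ generated by $b-b'$, and put $W_0=1$. For $f\in J$ and $j\ge1$ we have $fW_j=0$ and $W_j^*W_jf=f$. For distinct $i,j\ge1$ we have $W_i^*W_j=0$, because the eigenvalues of $b$ differ. Hence
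$$\pi(f\otimes e_{ij})=W_ifW_j^*$$
defines a $*$-homomorphism $M_{m+1}(J)\to\mathcal C$. It satisfies
$$\pi(y)b=\pi(yD(b)),\qquad b'\pi(y)=\pi(D(b')y),\qquad b-b'=\pi(D(b)-D(b')).$$

The unitary $V=v(b')^*v(b)$ has $V-1\in M_{m+1}(J)$. So $U=1+\pi(V-1)$ is unitary, and
$$Ub-b'U=\pi\big(VD(b)-D(b')V\big)$$
has norm at most $2/m$. ∎

Fix a window $K$ and a finite inverse-closed set $\mathcal F_0$ of bisections in $K$. Fix also a finite set $\mathcal F$ of products of at most $\ell$ members of $\mathcal F_0$, and an integer $m$. Put
$$B=C^*(G),\qquad B_\infty=\ell^\infty(B)/c_0(B),\qquad\mathcal C=B_\infty\cap\mathcal F_0'.$$
Sequences are indexed by $\rho=1,2,\dots$

Call a positive contraction $b\in\mathcal C$ *$\varepsilon$-flat* if there are cpc maps $\psi_\rho:B\to F_\rho$ into finite-dimensional algebras, and cpc order zero maps $\varphi_\rho:F_\rho\to B$, such that
$$\|bS-(\varphi_\rho\psi_\rho(S))_\rho\|\le\varepsilon\qquad(S\in\mathcal F).$$
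Conjugation by a unitary of $\mathcal C$ preserves this property, since unitaries lift to sequences of unitaries.

Suppose $b\in\mathcal C$ is represented by locally constant functions $b_\rho:X\to[0,1]$ whose supports are $K^\ell$-small for large $\rho$. Then $b$ is $0$-flat, with $\varphi_\rho$ taking values in the corner over $\operatorname{supp}b_\rho$. Indeed, by Lemma 2.1 the elements $b_\rho^{1/2}Sb_\rho^{1/2}$ lie in the span $F_\rho$ of a frame over that support. Let $\psi_\rho$ be compression by $b_\rho^{1/2}$ followed by a cpc projection onto $F_\rho$, and let $\varphi_\rho$ be the inclusion.

Now let $G$ be as in Section 3. For each $\rho$, take $U_t$ and $M$ from Lemma 3.2 for $(K,1/\rho)$. Put $\partial_t=\{x:U_t\text{ cuts }K\cdot x\}$. Choose a frame $\mathcal T_t$ for $\langle K|_{U_t}\rangle\cup X$ such that $U_t$, $\partial_t$ and all $S|_{U_t}$ with $S\in\mathcal F_0$ are unions of members.

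A *$\rho$-system* consists of a $K^{3\rho}$-small set $N$, a clopen set $P$, and bisections $\theta_{t,j}$ $(1\le j\le m)$ commuting with $\mathcal T_t$, such that:

- $s(\theta_{t,j})\supset X\setminus(N\cup P)$;
- the sets $K^\rho\cdot r(\theta_{t,j})$ are pairwise disjoint subsets of $N$.

Proposition 3.5 provides $\rho$-systems with $P=\emptyset$. Nonempty $P$ will occur in Section 6. Given a $\rho$-system, define
$$a=\sum_{t,j}\Big(1-\frac jm\Big)\tau_{r(\theta_{t,j})},\qquad\tau=\tau_N,\qquad W_j=M^{-1/2}\sum_t\theta_{t,j}1_{U_t}.$$
The ranges of the $\theta_{t,j}$ are disjoint, and each point lies in exactly $M$ sets $U_t$. So $W_j^*W_j$ is a function bounded by $1$, and
$$W_j^*W_j=1\text{ on }X\setminus(N\cup P),\qquad(1-a)W_j=\tfrac jmW_j,\qquad\tau W_j=W_j.\tag{4.1}$$

The $W_j$ are approximately central. For $S\in\mathcal F_0$ and $\theta_t=\theta_{t,j}1_{U_t}$,
$$\theta_tS-S\theta_t=\theta_tS1_{X\setminus U_t}-1_{X\setminus U_t}S\theta_t.$$
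As $t$ varies, each term on the right gives a family of bisections with disjoint ranges, whose $t$-th member has source inside $\partial_t$. For the second term this uses that $\theta_t$ preserves $\partial_t$. Each point lies in at most $M/\rho$ sets $\partial_t$. So each family has a sum of norm at most $\sqrt{M/\rho}$, and
$$\|[W_j,S]\|\le2/\sqrt\rho.$$

A sequence of $\rho$-systems therefore defines elements $a,\tau,W_j\in\mathcal C$. Both $a$ and $\tau-a$ are $0$-flat, because $K^\rho\cdot N$ is $K^\rho$-small.

**Proof of Theorem C.** Take $P=\emptyset$. By (4.1), Lemma 4.1 applies to $b=1-a$ and $b'=\tau-a$. The two $0$-flat elements $a$ and $U^*b'U$ then have sum within $2/m$ of $1$. The set $\mathcal F$ can be any finite set of bisections, bisections span a dense subspace, and $m$ is arbitrary. Hence $\dim_{\rm nuc}B\le1$. ∎

## 5. Periodicity: proof of Theorem A

We call $c(g)$ the *degree* of $g$. The first lemma does not require second countability.

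**Lemma 5.1.** *Let $G$ be amenable, let $c:G\to\mathbb Z^k$ be a continuous cocycle injective on isotropy groups, and let $H\le\mathbb Z^k$ have rank $j$. Suppose that:*

- *for each $h\in H$, the isotropy arrows of degree $h$ form a bisection $u_h$ with source $X$;*
- *every isotropy arrow has degree in $\mathbb QH$.*

*Then $\dim_{\rm nuc}C^*(G)\le2j+1$.*

*Proof.* The $u_h$ are central unitaries. So $C^*(G)$ is a $C(\widehat H)$-algebra, where $\widehat H\cong\mathbb T^j$.

The group $H$ acts on $G$ by multiplication by the $u_h$. This action has a clopen fundamental domain, namely the preimage under $c$ of a transversal for $\mathbb Z^k/H$. So $G/H$ is a Hausdorff ample groupoid. Its isotropy groups have order at most $[\mathbb QH\cap\mathbb Z^k:H]$. It is amenable, by summing $\xi$ over $H$-orbits.

Summation over $H$-orbits maps the $*$-algebra spanned by the bisections of $G$ onto that of $G/H$. Its kernel is spanned by the elements $f-u_hf$. So the fibre of $C^*(G)$ at the trivial character is $C^*(G/H)$. The gauge action of $\mathbb T^k$ permutes the fibres transitively. By Theorem C, all fibres have nuclear dimension at most one.

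Choose two-coloured approximations in each fibre and lift their order zero maps. By upper semicontinuity of the fibre norms, each approximation remains valid on a neighbourhood of its point. Patch them with a subordinate partition of unity on $\mathbb T^j$ that splits into $j+1$ orthogonal families. This uses $2(j+1)$ colours. ∎

From now on $G$ is as in Theorem A, and $B=C^*(G)$.

### Patches

Let $H\le\mathbb Z^k$ have basis $h_1,\dots,h_j$, and let $L\subset G$ be compact open. We call
$$Y=\{x:\text{for each }i,\ L\cap G_x^x\text{ contains an arrow of degree }h_i\}$$
an *$H$-patch*, of *rank* $j$. For $H=0$ it is $X$.

A set is *$H$-periodic* if it lies in an $H$-patch. This property is preserved by finite unions, by $A\mapsto K\cdot A$ for a window $K$, and by passing to a subgroup of $H$. A set that is both $H$-periodic and $H'$-periodic is $(H+H')$-periodic.

Write $u_h(x)$ for the unique arrow of degree $h$ in $G_x^x$, when it exists. The isotropy arrows of degree $h_i$ in $L$ form a compact set on which $s$ is injective. Hence $Y$ is compact, and $u_h$ is continuous on $Y$ for all $h\in H$.

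Suppose $g\in G|_Y$, and $g'$ is close to $g$ with $s(g')\in Y$. Then
$$u_{h_i}(r(g'))=g'u_{h_i}(s(g'))g'^{-1}$$
is close to $u_{h_i}(r(g))\in L$, so $r(g')\in Y$. The same holds with $r$ and $s$ exchanged. Therefore
$$G_Y:=G|_Y\cup G|_{X\setminus Y}$$
is an *open* subgroupoid in which $Y$ is closed and invariant.

In particular, $G|_Y$ is ample, each $u_h(Y)$ is a bisection of it, and $C^*(G|_Y)$ is a quotient of $C^*(G_Y)\subset B$. For any window $K$, compactness gives $K|_U\subset G_Y$ for all sufficiently small clopen neighbourhoods $U$ of $Y$.

### Approximation near a patch

Fix a finite set $\mathcal F$ of bisections and a window $K$ containing them. A *cutoff* is a locally constant function $e:X\to[0,1]$. It is *$\eta$-slow* if it changes by at most $\eta$ along arrows of $K$. In that case
$$\|e^{1/2}Se^{1/2}-eS\|\le\eta\qquad(S\in\mathcal F).\tag{5.1}$$

A cutoff $e$ is *$(n,\eta)$-good* if
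$$\Big\|e^{1/2}Se^{1/2}-\sum_{l=1}^n\varphi_l\psi_l(S)\Big\|<\eta\qquad(S\in\mathcal F)$$
for some cpc maps $\psi_l$ from $B$ to finite-dimensional algebras and some cpc order zero maps $\varphi_l$ into the corner over $\operatorname{supp}e$. A sum of $(n,\eta)$-good cutoffs with disjoint supports is $(n,\eta)$-good.

**Lemma 5.2.** *Let $Y$ be an $H$-patch of rank $j$, and let $\eta>0$. There is a set $E\subset Y$, contained in finitely many patches of rank $j+1$, with the following property.*

*Let $U\supset Y$ be clopen with $K|_U\subset G_Y$, and let $e$ be a cutoff supported in $U\setminus E$. Then there is a cutoff $z$ such that $z=1$ on $Y$, $z$ changes by at most $\eta$ along $K|_U$, and $ze$ is $(2j+2,\eta)$-good.*

*Proof.* Put $A=C^*(G|_Y)$. Exhaust $G|_Y$ by increasing compact open sets $L_n$. Let $E_n$ be the set of points fixed by an arrow of $L_n$ with degree outside $\mathbb QH$. Each $E_n$ lies in finitely many patches of rank $j+1$. It is empty if $j=k$.

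*Claim.* There is $n$ with the following property. For every locally constant $e:Y\to[0,1]$ vanishing on $E_n$, there are $2j+2$ cpc maps $\psi_l:A\to F_l$ into finite-dimensional algebras, and cpc order zero maps $\varphi_l$ into the corner of $A$ over $\operatorname{supp}e$, with
$$\Big\|e^{1/2}(S|_Y)e^{1/2}-\sum_l\varphi_l\psi_l(S|_Y)\Big\|<\eta\qquad(S\in\mathcal F).\tag{5.2}$$

Suppose not, and choose counterexamples $e_n$ with supports $V_n$. Let $\widehat Y$ be the Stone space of the Boolean algebra of all sequences of clopen subsets of $Y$. The groupoid $G|_Y$ acts on $\widehat Y$, and $A$ embeds in the algebra of the action groupoid.

Let $\widehat G$ be the reduction of this action groupoid to the clopen set given by $(V_n)_n$. Its unit space is the union of the open invariant set $\bigsqcup_nV_n$ and its closed complement $V_\infty$. Thus
$$C^*(\widehat G)\Big/\bigoplus_n1_{V_n}A1_{V_n}\cong C^*(\widehat G|_{V_\infty}).$$

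Each $u_h(Y)$ acts trivially on $\widehat Y$. Now let $S'$ be a bisection of $G|_Y$ of constant degree outside $\mathbb QH$. For large $n$ it fixes no point of $V_n$. Its graph on $V_n$ has degree at most two, so greedy colouring along a fine clopen partition gives a proper clopen $3$-colouring of $V_n$. These colourings extend to $V_\infty$ and show that $S'$ fixes no point there.

By Lemma 5.1, the quotient above has nuclear dimension at most $2j+1$. The $e_n$ define a continuous function $\hat e$ on the units of $\widehat G$. Approximate the images of the elements $\hat e^{1/2}(S|_Y)\hat e^{1/2}$ in the quotient with $2j+2$ colours. Precompose the downward maps with $y\mapsto\hat e^{1/2}y\hat e^{1/2}$, defined on $A$. Lift the order zero maps to $C^*(\widehat G)$ and restrict them to $V_n$. For large $n$ this gives (5.2) for $e_n$, a contradiction. The claim follows.

Take $E=E_n$, and let $U$ and $e$ be as in the lemma. Apply the claim to $e|_Y$. Lift each $\varphi_l$ to a cpc order zero map $\tilde\varphi_l$ into the corner of $C^*(G_Y)$ over $\operatorname{supp}e$. Pull $\psi_l$ back to $C^*(G_Y)$, extend it to $B$, and precompose with compression by $1_U$. The resulting map $\tilde\psi_l$ sends $S$ to $\psi_l(S|_Y)$. The errors
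$$y_S=e^{1/2}Se^{1/2}-\sum_l\tilde\varphi_l\tilde\psi_l(S)\in C^*(G_Y)$$
have norm less than $\eta$ modulo the ideal $C^*(G|_{X\setminus Y})$.

Let $1-z$ run through a quasicentral approximate unit of this ideal, consisting of convex combinations of indicators of compact open subsets of $X\setminus Y$. Eventually $z$ changes by at most $\eta$ along $K|_U$, and $\|z^{1/2}y_Sz^{1/2}\|$ stays below a constant less than $\eta$. The maps $z^{1/2}\tilde\varphi_l(\cdot)z^{1/2}$ are asymptotically of order zero. Perturb them to cpc order zero maps within the corner over $\operatorname{supp}(ze)$. This shows that $ze$ is $(2j+2,\eta)$-good. ∎

### The induction

Put $n_j=\sum_{i=j}^k(2i+2)$. We prove the following by downward induction on $j$.

> For every $\eta>0$ and every finite union $C$ of patches of rank $j$, there is an $\eta$-slow, $(n_j,\eta)$-good cutoff equal to $1$ on $C$.

For $j=k+1$ there are no patches, and we take the cutoff $0$.

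Assume the statement for $j+1$, and choose $\rho\ge1/\eta$. Merge the patches whose subgroups have the same rational span, replacing those subgroups by their intersection. Thus $C=\bigcup_iC_i$, where $C_i$ is compact and $H_i$-periodic, and the $H_i$ have rank $j$ and distinct rational spans.

Choose $H_i$-patches $Y_i\supset K^\rho\cdot C_i$, and let $E_i\subset Y_i$ come from Lemma 5.2. The sets $E_i$, and the intersections $Y_i\cap Y_{i'}$ for $i\ne i'$, lie in finitely many patches of rank $j+1$. By induction there is an $\eta$-slow, $(n_{j+1},\eta)$-good cutoff $f'$ equal to $1$ on all of them.

Choose clopen sets $U_i\supset Y_i$ with $K|_{U_i}\subset G_{Y_i}$ and $U_i\cap U_{i'}\subset\{f'=1\}$ for $i\neq i'$. Choose clopen sets $C_i'\supset C_i$ with $K^\rho\cdot C_i'\subset U_i$. The cutoffs
$$e_i=\tau_{C_i'}(1-f')$$
have disjoint supports, contained in $U_i\setminus E_i$. Let $z_i$ come from Lemma 5.2.

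Every $K$-arrow with an end in $\operatorname{supp}e_i$ lies in $K|_{U_i}$, so $z_ie_i$ is $3\eta$-slow. Hence
$$f''=\sum_iz_ie_i=\max_iz_ie_i$$
is $3\eta$-slow and $(2j+2,\eta)$-good. The cutoff $f'+f''$ equals $1$ on $C$ and is $4\eta$-slow. By (5.1) it is $(n_j,10\eta)$-good. Since $\eta$ is arbitrary, the induction is complete.

For $j=0$ and $C=X$, the cutoff is $1$. So
$$\dim_{\rm nuc}B\le n_0-1=(k+1)(k+2)-1 .$$
This proves Theorem A. ∎

## 6. Graph algebras: proof of Theorem B

The generators of $C^*(E)$ that belong to a finite subgraph generate a quotient of the Toeplitz algebra of that subgraph. So it suffices to treat $B=\mathcal TC^*(E)$ with $E$ finite.

Then $B=C^*(G)$, where $X$ is the compact space of finite and infinite paths, and $G$ is generated by the bisections $S_e:z\mapsto ez$ [17]. Let $\mathcal F_0$ consist of the vertex projections and the $S_e^{\pm1}$, and let $K$ be their union. Fix $\mathcal F$, $\ell$ and $m$ as in Section 4, and fix $\varepsilon>0$. Distances count $K$-steps.

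### Coordinates near periodic orbits

The points with nontrivial isotropy are the eventually periodic paths. For each orbit $O$ of such paths, fix a closed path $\mu$, not a proper power, with $\mu^\infty\in O$. Each $y\in O$ is uniquely $\nu_y\mu^\infty$ with $\nu_y$ not ending in $\mu$.

The *radius* of $y$ is its distance from the set of shifts of $\mu^\infty$. Let $O_R$ be the finite set of points of radius at most $R$. The *depth* of a path $z$ is the number of initial copies of $\mu$ in it, possibly $\infty$. Write $(y,z)$ for $\nu_yz$, and put
$$\operatorname{Box}(R,d)=\{(y,z):y\in O_R,\ \operatorname{depth}z\ge d\}.$$

For fixed $R$, these clopen sets shrink to $O_R$ as $d\to\infty$, and the coordinates are unique for large $d$. In these coordinates,
$$S_e(y,z)=\begin{cases}(ey,z)&\text{if }ey\ne\mu^\infty,\\(ey,\mu z)&\text{if }ey=\mu^\infty.\end{cases}\tag{6.1}$$
So a step changes radius and depth by at most one, and it changes $z$ only between points of radius zero.

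### A principal extension

Let $X_0$ be the dense invariant set of paths that are not eventually periodic. It includes all finite paths. Consider the subsets $A\subset X_0$ with these two properties:

- $1_A$ is constant near every point of $X$, except for finitely many eventually periodic points, called *singular*;
- near each singular point $y$, membership of $(y,z)$ in $A$ depends only on the depth of $z$ modulo some integer.

These sets form a Boolean algebra. It contains the clopen sets of $X$, restricted to $X_0$, and it is invariant under bisections. Let $\widetilde X\to X$ be its Stone space, and put $\widetilde G=G\ltimes\widetilde X$. Then $\widetilde G$ is amenable and $B\subset C^*(\widetilde G)$.

The groupoid $\widetilde G$ is principal. Indeed, a point over $\mu^\infty$ has a well-defined depth modulo every integer, and a nontrivial isotropy arrow shifts depth by a nonzero constant.

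We describe clopen sets and bisections of $\widetilde G$ by their restrictions to the dense set $X_0$. Each bisection is a finite union of bisections of $G$ restricted to sets $A$ as above. Take the sets $U_t$ and the frames $\mathcal T_t$ of Section 4 in $\widetilde G$.

**Lemma 6.1.** *For each $\rho$ there is a $\rho$-system $(N',P,\theta'_{t,j})$ in $\widetilde G$ with these properties.*

1. *$N'$, $\theta'_{t,j}$ and $\theta'_{t,j}1_{U_t}$ all come from $G$.*
2. *$P$ is a union of boxes $\operatorname{Box}(R,d+\rho)$, one for each of finitely many orbits.*
3. *The corresponding boxes $\operatorname{Box}(R+2\rho,d-\rho)$ have unique coordinates, and are disjoint from each other and from $N'$.*

*Proof.* Number the pairs $(t,j)$ by $\lambda=1,\dots,p$, and write $\mathcal T_\lambda$ for the corresponding frame $\mathcal T_t$. Take $N$ and $\theta_\lambda$ from Proposition 3.5 for $\widetilde G$ and $L=K^{3\rho}$.

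Choose $D\ge3\rho$ such that $T_\lambda,\theta_\lambda\subset K^D$ and the $L$-components of $N$ have diameter at most $D$. Let $\Sigma$ be the finite set of singular points occurring in $N$, the frames and the $\theta_\lambda$. Let $q$ be a common modulus for them. We make the following choices for each orbit $O$ meeting $\Sigma$.

*Radii.* Choose $R\ge D$ with $\Sigma\cap O\subset O_{R-D}$. Increase $R$ so that each cell of each frame that meets $O\setminus O_R$ meets $O$ infinitely often.

For each $\lambda$ and each $T_\lambda$-class meeting $O_{R+2\rho}\setminus O_R$, pick a point $y$ in that intersection. Then pick $y'\in O$ in the same cell as $y$. Choose all these finitely many points $y'$ at radius greater than $R+10D$ and at mutual distances greater than $10D$. Choose $R'$ exceeding $R$, and the radius of every $y'$, by at least $10D$.

*Charts.* Choose $d_0$ so large that the charts $\operatorname{Box}(R'+6D,d_0)$ have unique coordinates, are disjoint for different orbits, and contain no point of $\Sigma$ at finite depth. Require also that, in each chart, all the data depend only on $y$ and on the depth modulo $q$, and only on $y$ when $y\notin\Sigma$. Put
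$$H=\operatorname{Box}(R',d_0+6D),\qquad H^+=\operatorname{Box}(R'+2D,d_0+4D).$$
Finally take $d\ge d_0+20D+10Dqp$. From here on, each box stands for the union of the corresponding boxes over the orbits meeting $\Sigma$. Define
$$N'=(N\cup H^+)\setminus\operatorname{Box}(R+2\rho,d-\rho),\qquad P=\operatorname{Box}(R,d+\rho).$$

*The bisections.* The complement of $N'\cup P$ is covered by three sets. For each we give a bisection commuting with $\mathcal T_\lambda$ whose source contains it.

(a) *The complement of $N\cup H^+$.* Restrict $\theta_\lambda$ to the points $x$ for which neither $T_\lambda\cdot x$ nor its image meets $H$. The discarded points lie in $K^{2D}\cdot H\subset H^+$.

(b) *The shell where the radius lies in $(R,R+2\rho]$ and the depth is at least $d-\rho$.* Use
$$(S\cdot y,z)\longmapsto(S\cdot y',z)\qquad(S\in\mathcal T_\lambda,\ \operatorname{depth}z\ge d-\rho).$$
On these classes the frame does not change $z$, and its action does not depend on $z$. Since $y$ and $y'$ lie in the same cell and $\widetilde G$ is principal, this is a bisection commuting with $\mathcal T_\lambda$.

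(c) *The band where the radius is at most $R$ and the depth lies in $[d-\rho,d+\rho)$.* On its $T_\lambda$-saturation, delete $10Dq\lambda$ initial copies of $\mu$ from $z$. This commutes with the frame, by (6.1) and periodicity modulo $q$.

As $\lambda$ varies, the $D$-neighbourhoods of the ranges in (b) and (c) are pairwise disjoint. They lie in $H$ and miss $\operatorname{Box}(R+2\rho,d-\rho)$. The $D$-neighbourhood of that box also lies in $H$. The ranges in (a) avoid $H$, and their $\rho$-neighbourhoods are disjoint subsets of $N$.

For each $\lambda$, remove the overlaps between the three invariant sources, and let $\theta'_\lambda$ be the union of the three bisections. Then the sets $K^\rho\cdot r(\theta'_\lambda)$ are pairwise disjoint subsets of $N'$.

The sources of the $\theta'_\lambda$, and the set $N'$, miss a neighbourhood of $\Sigma$. Near every other point, the sets and bisections just used come from $G$. This gives (1), and (2) and (3) hold by construction.

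*Smallness of $N'$.* It suffices to bound the sizes of the $L$-components of $N'$ in $X_0$. A component that misses $H^+$ lies in $N$.

Consider a component that meets $H^+$. Between visits to $H^+$, an $L$-path in $N'$ travels distance at most $3D$, and so stays in the chart. By (6.1), the component therefore lies in a single set
$$\{(y,\mu^iz_0):y\in O_{R'+6D},\ i\ge0\}.$$
Points of $N'$ of depth at least $d-\rho$ have radius greater than $3\rho$, so $L$-steps from them preserve depth. The component thus either has constant depth or has all its depths below $d-\rho$. In both cases its size is bounded. ∎

These systems give elements $a,\tau,W_j\in\mathcal C=B_\infty\cap\mathcal F_0'$ satisfying (4.1). The estimates of Section 4 hold in $C^*(\widetilde G)$, and the representatives lie in $B$ by (1). A clopen subset of $X$ that is small in $\widetilde G$ is small in $G$. So $a$ and $\tau-a$ are still $0$-flat. Their representatives vanish on the boxes $\operatorname{Box}(R+\rho,d)$.

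### Two colours inside the boxes

Let $\mathscr T$ be the classical Toeplitz algebra on $\ell^2(\mathbb N)$, with Toeplitz operators $T_f$. Put
$$\beta_\rho=\operatorname{diag}\big(\min(i/\rho,1)\big)_{i\ge0}\in\mathscr T.$$
The class $\beta=(\beta_\rho)\in\mathscr T_\infty$ commutes with $\mathscr T$ and annihilates the compact operators. So $f\mapsto\beta T_f$ is a cpc order zero map on $C(\mathbb T)$ with commuting range.

Choose a partition of unity $p_1,\dots,p_{2J}$ on $\mathbb T$, supported on short arcs around points $\zeta_i$, in which distinct functions of the same parity are orthogonal. For $l=0,1$, lift the order zero map sending the minimal projections of $\mathbb C^J$ to the elements $\beta T_{p_i}$ with $i\equiv l \pmod 2$. This gives cpc order zero maps $\varphi_{l,\rho}:\mathbb C^J\to\mathscr T$.

For each box, the coordinates give a $*$-homomorphism from $M_{O_{R+\rho}}\otimes\mathscr T$ into the corner of $B$ over $\operatorname{Box}(R+\rho,d)$. Matrix units change $y$, and the shift acts by $z\mapsto\mu z$.

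Let $\alpha_\rho$ be the diagonal matrix that equals $1$ on $O_R$ and decreases linearly to $0$ at radius $R+\rho$. Summing over the boxes, define
$$c_l=\big(\alpha_\rho\otimes\varphi_{l,\rho}(1)\big)_\rho\in B_\infty\qquad(l=0,1).$$
These are commuting positive contractions, orthogonal to $a$ and $\tau$. Their sum is represented by the functions $\alpha_\rho\otimes\beta_\rho$, which equal $1$ on $P$.

We check that $c_l$ lies in $\mathcal C$ and is $\varepsilon$-flat. For $\zeta\in\mathbb T$, let $\pi_\zeta$ be the representation of $B$ on $\ell^2(O)$ in which $S_e$ sends $\delta_y$ to $\delta_{ey}$, multiplied by $\zeta$ when $ey=\mu^\infty$. For $S\in\mathcal F$,
$$\pi_\zeta(S)=\sum_{|n|\le\ell}\zeta^nA_n,$$
where the $A_n$ are contractions that move points by at most $\ell$.

Let $\iota$ be the identity function on $\mathbb T$. By (6.1), $S$ acts in the box as $\sum_nA_n\otimes T_{\iota^n}$, except at radii within $\ell$ of $R+\rho$ and at depths within $\ell$ of $d$. Those regions are annihilated by $c_l$ in $B_\infty$. Moreover $\|[\alpha_\rho,A_n]\|\le\ell/\rho$. Hence $c_l$ commutes with $S$. The same argument applies to $\mathcal F_0$, so $c_l\in\mathcal C$.

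Now use the cpc maps
$$w\longmapsto\bigoplus_{i\equiv l}\alpha_\rho^{1/2}\pi_{\zeta_i}(w)\alpha_\rho^{1/2}\in M_{O_{R+\rho}}\otimes\mathbb C^J$$
and the order zero maps $\mathrm{id}\otimes\varphi_{l,\rho}$, summed over the boxes. They approximate $c_lS$ in $B_\infty$ with error at most
$$\sum_{|n|\le\ell}\ \max_i\ \sup_{\zeta\in\operatorname{supp}p_i}|\zeta^n-\zeta_i^n|.$$
This is at most $\varepsilon$ when the arcs are short enough. All these estimates are uniform over the boxes.

### Conclusion

The elements $a+c_1$ and
$$b'=(\tau-a)+c_0$$
are $\varepsilon$-flat, because in each sum the order zero maps take values in orthogonal corners. Put $b=1-a-c_1$. Then $b$ and $b'$ are commuting positive contractions, and
$$b-b'=1-\tau-c_0-c_1$$
is represented by functions vanishing on $N'\cup P$.

By (4.1), the hypotheses of Lemma 4.1 hold. We obtain a unitary $U\in\mathcal C$ with
$$\big\|(a+c_1)+U^*b'U-1\big\|\le2/m.$$
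Both summands are $\varepsilon$-flat. Since $\mathcal F$, $m$ and $\varepsilon$ are arbitrary, $\dim_{\rm nuc}B\le1$. This proves Theorem B. ∎

## References

1. A. an Huef, S. Kang, I. Raeburn, *Spatial realisations of KMS states on the C\*-algebras of higher-rank graphs*, J. Math. Anal. Appl. (2015).
2. J. Christensen, *KMS states on the Toeplitz algebras of higher-rank graphs*, J. Math. Anal. Appl. (2020).
3. S. Evington, G. Faurot, C. Schafhauser, *The nuclear dimension of extensions and graph C\*-algebras*, arXiv:2611.03082.
4. C. Schafhauser, A. Tikuisis, S. White, *Nuclear C\*-algebras: 99 problems* (problem numbering as cited in [3]).
5. E. Ruiz, A. Sims, A. Sørensen, *UCT-Kirchberg algebras have nuclear dimension one*, Adv. Math. (2015).
6. J. Bosa, J. Gabe, A. Sims, S. White, *The nuclear dimension of $\mathcal O_\infty$-stable C\*-algebras*, Adv. Math. (2022).
7. D. Pask, *Nuclear dimension, pure infiniteness and real rank for higher rank graph C\*-algebras*, arXiv:2607.27691.
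8. D. Pask, A. Sierakowski, A. Sims, *Unbounded quasitraces, stable finiteness and pure infiniteness*, arXiv:1705.01268.
9. E. Guentner, R. Willett, G. Yu, *Dynamic asymptotic dimension: relation to dynamics, topology, coarse geometry, and C\*-algebras*, arXiv:1510.07769.
10. A. an Huef, D. Williams, *Nuclear dimension of groupoid C\*-algebras with large abelian isotropy, with applications to C\*-algebras of directed graphs and twists*, arXiv:2412.10241.
11. I. Hirshberg, J. Wu, *The nuclear dimension of C\*-algebras associated to homeomorphisms*, arXiv:1509.01508; and *Long thin covers and nuclear dimension* (2023).
12. S. Wei, *Nuclear dimension of Cuntz–Pimsner C\*-algebras of one-sided subshifts*, arXiv:2612.05346.
13. E. Glasner, C. Liu, *Comparison and almost finiteness for actions of amenable groups*, arXiv:2609.23702.
14. G. Elek, Á. Timár, *The almost finite–purely infinite dichotomy for minimal amenable ample groupoids*, arXiv:2610.06713.
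15. C. Liu, X. Ma, J. Wu, *Groupoid strict comparison for ample groupoids: fiberwise supramenability and topological amenability*, arXiv:2610.08511.
16. L. Guo, K. Li, J. Zhang, J. Zhu, *Nuclear dimension of uniform Roe algebras*, arXiv:2611.18311.
17. C. Farthing, P. Muhly, T. Yeend, *Higher-rank graph C\*-algebras: an inverse semigroup and groupoid approach*, Semigroup Forum (2005).
18. J. Renault, D. Williams, *Amenability of groupoids arising from partial semigroup actions and topological higher rank graphs*, Trans. Amer. Math. Soc. (2017).
19. W. Winter, *Nuclear dimension and $\mathcal Z$-stability of pure C\*-algebras*, Invent. Math. (2012); A. Tikuisis, *Nuclear dimension, $\mathcal Z$-stability, and algebraic simplicity for stably projectionless C\*-algebras*, Math. Ann. (2014).
20. J. Castillejos, S. Evington, A. Tikuisis, S. White, W. Winter, *Nuclear dimension of simple C\*-algebras*, Invent. Math. (2021); J. Castillejos, S. Evington, *Nuclear dimension of simple stably projectionless C\*-algebras*, Anal. PDE (2020).
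21. J.-L. Tu, *La conjecture de Baum–Connes pour les feuilletages moyennables*, K-Theory (1999).
22. J. Carrión, J. Gabe, C. Schafhauser, A. Tikuisis, S. White, *Classifying \*-homomorphisms I: unital simple nuclear C\*-algebras* (2023).
23. M. Rørdam, *The stable and the real rank of $\mathcal Z$-absorbing C\*-algebras*, Internat. J. Math. (2004).
24. OpenAI, *Nuclear dimension and Jiang–Su stability without elementary subquotients*, preprint (2026), github.com/openai/math.
25. A. Kishimoto, *The Rohlin property for automorphisms of UHF algebras*, J. Reine Angew. Math. (1995).
26. L. Brake, W. Winter, *The Toeplitz algebra has nuclear dimension one*, Bull. Lond. Math. Soc. (2019).
27. W. Winter, J. Zacharias, *The nuclear dimension of C\*-algebras*, Adv. Math. (2010).
28. E. Kirchberg, W. Winter, *Covering dimension and quasidiagonality*, Internat. J. Math. (2004).
29. C. Anantharaman-Delaroche, J. Renault, *Amenable groupoids* (2000); N. Brown, N. Ozawa, *C\*-algebras and finite-dimensional approximations* (2008), §5.6.
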